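# Beyond One Round: The Round Complexity of Testing Monotonicity on Posets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-sided tester that makes its queries in $k$ rounds needs $N^{1/(2k)-o(1)}$ queries to test monotonicity of a real-valued function on an $N$-element poset, at any fixed distance below $1/2$. Polynomial lower bounds were previously known only for non-adaptive testers [Yos26]. The hard functions are nested multiplexers in the sense of Chen, Waingarten and Xie [CWX17], with Talagrand's terms replaced by cells that behave like a universal hash family.

We also give a one-sided $k$-round tester with $N^{1/(k+1)+o(1)}$ queries on every poset. The $k$-round query complexity is therefore $N^{\Theta(1/k)}$ for every fixed $k$. The same bounds hold for Boolean functions at a distance $N^{-o(1)}$.

## 1 Introduction

Property testing asks how little of a large object must be inspected to tell whether it has a property or is far from having it. Monotonicity was among the first properties studied in this way [EKKRV00, GGLRS00], and Fischer et al. [FLNRRS02] posed the problem in its general form.

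A poset $P$ with $N$ elements is given explicitly, and a function $f:P\to\mathbb R$ is available through an oracle. The function is *monotone* if $f(u)\le f(v)$ whenever $u\prec v$. It is *$\varepsilon$-far* from monotone if more than $\varepsilon N$ of its values must change to make it monotone. An $\varepsilon$-tester solves the following task:

> *Accept every monotone $f$, and reject every $f$ that is $\varepsilon$-far from monotone, each with probability at least $2/3$.*

Only queries to $f$ are counted. A tester is *one-sided* if it never rejects a monotone function. It has *$k$ rounds* if it submits $k$ batches of queries, each depending only on the answers to earlier batches. Thus one round means non-adaptive. This paper asks how the query complexity depends on $k$.

### 1.1 Previous work on posets and on rounds of adaptivity

Fischer et al. [FLNRRS02] showed that $O(\sqrt{N/\varepsilon})$ random queries suffice on every poset. They also used Ruzsa–Szemerédi graphs to prove a non-adaptive lower bound of $N^{\Omega(1/\log\log N)}$, which holds even for Boolean functions.

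Yoshida [Yos26] recently settled the non-adaptive real-valued case with a lower bound of $N^{1/2-o(1)}$. We refer to the current version of that paper, whose lower bounds are all non-adaptive. Both constructions hide a single index that selects a matching, and their analyses stop applying once a first round can learn that index. For two or more rounds, the published lower bounds that we know of are at most logarithmic in $N$. An example is the $\Omega(\log N)$ bound on the line [EKKRV00, Fis04].

Much more is known for Boolean functions on the hypercube $\{0,1\}^n$, where $\tilde O(\sqrt n)$ non-adaptive queries suffice [KMS15]. Belovs and Blais [BB16] proved an adaptive lower bound of $\tilde\Omega(n^{1/4})$ using Talagrand's random DNFs [Tal96]. Chen, Waingarten and Xie [CWX17] raised it to $\tilde\Omega(n^{1/3})$ with a two-level construction. Chen et al. [CCCPS25] added more levels and obtained $n^{1/2-c}$, as well as $\tilde\Omega(\sqrt n)$ for any constant number of rounds. On the hypercube, then, extra rounds bring essentially nothing.

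Canonne and Gur [CG17] began the systematic study of rounds in property testing, and asked for strong hierarchies among natural properties. Ben-Eliezer and Canonne [BC18] found a hierarchy for a forbidden order pattern.

### 1.2 Our results

The main result is a polynomial lower bound against any constant number of rounds.

**Theorem 1 (Real-valued functions).** *Fix $\varepsilon\in(0,1/2)$ and let $k=k(N)=o(\log N/\log\log N)$. For every large $N$ there is an explicit $N$-element poset on which every two-sided $k$-round $\varepsilon$-tester makes at least $N^{(1-o(1))/(2k)}$ queries.*

For $k=1$ this recovers the exponent of [Yos26]. It also shows that a tester with polylogarithmically many queries needs $\Omega(\log N/\log\log N)$ rounds. The same posets are hard for Boolean functions at a smaller distance.

**Theorem 2 (Boolean functions).** *For every fixed $k$ there is $\varepsilon=N^{-o(1)}$ such that, on the posets of Theorem 1, every two-sided $k$-round $\varepsilon$-tester for Boolean functions makes at least $N^{1/(2k)-o(1)}$ queries.*

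Both exponents are optimal to within a factor smaller than two.

**Theorem 3 (Upper bound).** *For all integers $k,t\ge1$, every poset with $N\ge4$ elements has a one-sided $k$-round $\varepsilon$-tester for real-valued functions with query complexity*
$$N^{\frac1{k+1}+\frac2t}\cdot\left(\frac{\log N}{\varepsilon}\right)^{O((5t)^{k-1})}.$$
*For fixed $k$ and $\varepsilon\ge N^{-o(1)}$, letting $t$ grow slowly gives $N^{1/(k+1)+o(1)}$.*

In particular, the worst-case cost with $2k$ rounds is polynomially smaller than the cost with $k$ rounds. Figure 1 summarizes the bounds.

| Rounds | Published upper bound | Published lower bound | This work |
|---|---|---|---|
| $1$ | $O(\sqrt N)$ [FLNRRS02] | $N^{1/2-o(1)}$ [Yos26] | |
| fixed $k\ge2$ | $O(\sqrt N)$ [FLNRRS02] | $\Omega(\log N)$ [EKKRV00, Fis04] | between $N^{\frac1{2k}-o(1)}$ and $N^{\frac1{k+1}+o(1)}$ |

*Figure 1: Real-valued functions on the worst $N$-element poset, at a small constant distance.*

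### 1.3 An overview of our construction for Theorem 1

The central idea of [CWX17] is to read a random DNF as an addressing function, or *multiplexer*. It sends a point to the cell of the unique term that the point satisfies. Each cell then draws a multiplexer of its own, and independent secrets sit at the bottom. Points in different cells never form a violation, so a tester has to place two queries in one bottom cell. It was shown in [CCCPS25] that one round of queries gets past about one level of such a structure.

On the hypercube, nearby points usually share a cell, and the resulting bounds are at most logarithmic in the domain size. We keep the nested scheme and replace the terms. We need a poset with a family of multiplexers, indexed by *keys*, that has two properties:

1. **Order.** Each key gives a monotone address map, and two comparable points have the same address only if they share a cell.
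2. **Hashing.** Any two distinct points share a cell under a random key with probability close to one over the number of cells.

Yoshida's quadratic potentials give the first property, with the edges of a matching as cells. Blowing up each edge into a copy of a smaller poset keeps this property but destroys the second. The copies of a vertex always stay together, so a single batch can read every level.

One would like to shuffle the copies with a hash function seeded by the key. However, the first property compares two points under *every* key, and a wrong key would shuffle them differently.

We resolve this by cutting the key into $s$ blocks. Block $j-1$ seeds the shuffle in block $j$, and addresses are compared lexicographically. At the first block where two keys differ, they still use the same shuffle, so the order is correct there. Only one of the $s$ blocks goes unhashed.

To defeat $q$ queries, a level then needs $q^{2+o(1)}$ cells. Nesting $k$ levels gives $N=q^{2k+o(k)}$.

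### 1.4 An overview of the proofs

For Theorem 1 we add a random offset to each address, which makes a single function value independent of the key. We then show that after $r$ rounds, with high probability, no cell at depth $r$ contains two queries. This follows the pattern of pointer-chasing arguments [NW93, CG17]. Nested Ruzsa–Szemerédi graphs play a similar role in multi-pass streaming lower bounds [AS23].

The tester of Theorem 3 descends one level of a multiplexer per round. Fix a prior on $f$. After about $q$ random queries, the values at two random points are nearly independent under the posterior. This step is correlation rounding [BRS11, RT12].

Now draw a pair from the posterior distribution of violating pairs. If this does not find a violation, then the values at its two ends are strongly dependent. Local dependence together with global independence forces many large singular values. An argument of Arora, Barak and Steurer [ABS10, Ste10] turns these into a cell that is smaller by a factor of about $q$ and still rich in violations. The last round searches the final cell by the birthday paradox.

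**Organization.** Section 2 collects preliminaries. Theorems 1, 2 and 3 are proved in Sections 3, 4 and 5, respectively. Section 6 lists what remains open.

## 2 Preliminaries

### 2.1 Notation

Logarithms are in base two. A poset is *bipartite* if its elements are divided into left and right ones and every relation goes from left to right. For a matrix $A$ we write $\|A\|$, $\|A\|_F$ and $\|A\|_*$ for the spectral, Frobenius and nuclear norms. We write $\langle A,B\rangle$ for the entrywise inner product.

### 2.2 Distance to monotonicity

A pair $u\prec v$ is *violating* if $f(u)>f(v)$. The following fact is standard; see [FLNRRS02].

**Lemma 4.** *If the largest family of disjoint violating pairs has $\nu$ pairs, then the number of values that must change to make $f$ monotone lies between $\nu$ and $2\nu$.*

*Proof.* Every pair in the family needs a change. Conversely, discard the $2\nu$ elements of the family. The rest has no violating pair. Give each element the largest value of $f$ on a remaining element at or below it, or $\min f$ if there is none. This function is monotone and agrees with $f$ on the remaining elements. ∎

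### 2.3 Quadratic potentials

The following gadget is Yoshida's family of positive matchings [Yos26], with slightly different parameters. Let $s\ge2$, and let $K\ge2s$ and $M$ be powers of two. Set
$$I=[M]^s,\qquad \Theta=[KM]^s\times[KM^2],\qquad m=|\Theta|=K^{s+1}M^{s+2}.$$
For $x\in I$, let $E_x$ consist of the pairs $\big((a,b),(a-x,b+\|x\|^2)\big)$ that lie in $\Theta\times\Theta$. Define
$$\phi^L_x(a,b)=b+2\langle a,x\rangle-\|x\|^2,\qquad \phi^R_x(a,b)=b+2\langle a,x\rangle .$$

**Lemma 5.** *Each $E_x$ is a matching between a left and a right copy of $\Theta$, of size at least $(1-2s/K)m$. If $(\alpha,\beta)\in E_y$, then $\phi_x^R(\beta)-\phi_x^L(\alpha)=\|x-y\|^2$ for every $x\in I$.*

*Proof.* Each coordinate of $a-x$ leaves its range for at most a $1/K$ fraction of the points $(a,b)$. The entry $b+\|x\|^2$ does so for at most an $s/K$ fraction. The difference of the potentials is $\|y\|^2-2\langle y,x\rangle+\|x\|^2$. ∎

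## 3 Real-Valued Lower Bound

### 3.1 The multiplexer

Since $m$ is a power of two, we may identify $\Theta$ with the field $\mathbb F_m$ by any bijection. We also identify $I$ with a subset of this field. Put
$$\ell=\lceil\log N\rceil,\qquad \kappa=(\ell/M^s)^{s-1}.$$

Let $Q$ be a bipartite poset with at most $N$ elements. Name its elements by distinct strings $z\in\{0,1\}^\ell$, and let $H_z(x)=\sum_{i=1}^{\ell}z_ix^i\in\mathbb F_m[x]$.

The poset $\mathsf{Mux}(Q)$ has the elements $u=(z,\theta_1,\dots,\theta_s)\in Q\times\Theta^s$. We call $z$ the *projection* of $u$, and $u$ lies on the same side as $z$.

A *key* is a tuple $\xi=(x_1,\dots,x_s)\in I^s$. It assigns to $u$ the *types*
$$\tau_1=\theta_1,\qquad \tau_j=\theta_j+H_z(x_{j-1})\quad(2\le j\le s),$$
computed in $\mathbb F_m$. It also assigns the integer *address*
$$\Phi_\xi(u)=\big(\phi_{x_1}(\tau_1),\dots,\phi_{x_s}(\tau_s)\big),$$
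where $\phi$ stands for $\phi^L$ or $\phi^R$ according to the side of $u$.

The key has one *cell* for each $(e_1,\dots,e_s)\in E_{x_1}\times\dots\times E_{x_s}$. An element $u$ belongs to this cell if, for every $j$, its type $\tau_j$ is the endpoint of $e_j$ on the side of $u$. Three facts are immediate:

- The cells of a key are disjoint, and each contains exactly one element with each projection.
- The cells cover at least a $(1-2s/K)^s$ fraction of the elements. We call the other elements *stray*.
- By Lemma 5, $\Phi_\xi$ is constant on each cell of $\xi$.

Finally, we declare $u\prec v$ in $\mathsf{Mux}(Q)$ if their projections satisfy $z\prec z'$ and $u,v$ share a cell of some key. This is again a bipartite poset, and every cell is a copy of $Q$.

**Lemma 6.** *The multiplexer has the following properties.*

1. *(Order) Suppose a left element $u$ and a right element $v$ share a cell of the key $\xi'$, and let $\xi\ne\xi'$. Then $\Phi_\xi(v)-\Phi_\xi(u)$ is nonzero, and its first nonzero entry lies in $\{1,\dots,sM^2\}$.*
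2. *(Hashing) Two distinct elements share a cell for at most a $\kappa$ fraction of the keys.*

*Proof.* Write $\xi=(x_i)$ and $\xi'=(y_i)$, and let $j$ be the first position where they differ. The type $\tau_i$ depends on the key only through block $i-1$. Hence for each $i\le j$, the $i$th types of $u$ and $v$ under $\xi$ are the same as under $\xi'$, and they form a pair in $E_{y_i}$. By Lemma 5, the $i$th entry of $\Phi_\xi(v)-\Phi_\xi(u)$ equals $\|x_i-y_i\|^2$. This is zero for $i<j$ and lies in $\{1,\dots,sM^2\}$ for $i=j$. This proves the first item.

For the second item, elements on opposite sides share a cell for at most one key, by the first item. That is a fraction $M^{-s^2}\le\kappa$ of the keys.

Distinct elements $(z,\theta)$ and $(z',\theta')$ on the same side share a cell only if all their types agree. This is impossible when $z=z'$. When $z\neq z'$, it requires $x_{j-1}$ to be a root of $H_z-H_{z'}+\theta_j-\theta'_j$ for each $j=2,\dots,s$. These polynomials are nonconstant and have degree at most $\ell$. The blocks of a uniform key are independent, so the probability is at most $(\ell/|I|)^{s-1}=\kappa$. ∎

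### 3.2 Distributions

Let $P_0$ be a single comparable pair, and let $P_j=\mathsf{Mux}(P_{j-1})$. Then $|P_k|=2m^{sk}$, and the parameters will be chosen so that this is at most $N$.

Fix an integer $W>sM^2$. We define distributions $\mathcal D^j_{\rm yes}$ and $\mathcal D^j_{\rm no}$ over maps $F:P_j\to\mathbb Z_W^{sj+1}$.

For $j=0$, draw $\omega\in\mathbb Z_W$ uniformly and give the left element the value $\omega$. The right element gets $\omega$ in $\mathcal D^0_{\rm yes}$ and $\omega-1$ in $\mathcal D^0_{\rm no}$.

For $j\ge1$, both distributions use the following procedure:

1. Draw a uniform key $\xi$ and an independent uniform *offset* $o\in\mathbb Z_W^s$.
2. For each cell of $\xi$, and for each stray element, draw an independent map from the corresponding distribution on $P_{j-1}$.
3. If $u$ has projection $z$ and $F'$ is the map drawn for its cell, or for $u$ itself when it is stray, set
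$$F(u)=\big(\Phi_\xi(u)+o\bmod W,\ F'(z)\big).$$

Write $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ for the distributions on $P_k$. The first $sk$ digits of $F(u)$ are its *address digits*.

A draw defines a tree of *nodes*, and the nodes of each depth partition $P_k$. The root is $P_k$. The children of a node are the cells of its key, together with a singleton for each stray element. A singleton has itself as its only child. Each node of depth $r$ projects injectively into $P_{k-r}$ and owns one draw on $P_{k-r}$.

Nodes of depth $k$ are *leaves*, and a leaf with two elements is *full*. A full leaf is a comparable pair whose address digits agree. Full leaves cover at least a $1-2s^2k/K$ fraction of $P_k$.

**Lemma 7.** *Let $u\prec v$ in $P_k$, and let $F$ be any draw from either distribution. Either $\{u,v\}$ is a full leaf, or $F(u)$ and $F(v)$ differ in an address digit. In the second case, the first such digit satisfies $F(v)_i-F(u)_i\in\{1,\dots,sM^2\}$ modulo $W$.*

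*Proof.* We use induction on $k$; the case $k=0$ is clear. The elements $u,v$ share a cell of some key $\xi'$. If the key of the root is not $\xi'$, then the second case holds by Lemma 6, since the offset cancels and $W>sM^2$. Otherwise $u,v$ lie in one child of the root, their first $s$ digits agree, and their projections are comparable. The induction hypothesis applies to that child. ∎

**Lemma 8.** *Under either distribution on $P_j$, each single value $F(u)$ is uniform. For $j\ge1$ it is independent of the key $\xi$.*

*Proof.* The case $j=0$ is clear. For $j\ge1$, condition on $\xi$. The first $s$ digits are uniform because of the offset. The remaining digits are independent of these, and uniform by induction. ∎

Theorems 1 and 2 both rest on the following lemma, which we prove in Section 3.3.

**Lemma 9.** *Let $B$ be a deterministic $k$-round algorithm that makes at most $q$ queries to $F$. Then*
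$$\Big|\Pr_{F\sim\mathcal D_{\rm yes}}[B\text{ accepts}]-\Pr_{F\sim\mathcal D_{\rm no}}[B\text{ accepts}]\Big|\le kq^2\kappa .$$

*Proof of Theorem 1 assuming Lemma 9.* We first fix the parameters. Let
$$g=\frac{\log N}{k},\qquad s=\Big\lfloor (g/\log\log N)^{1/4}\Big\rfloor,$$
so that $s\to\infty$. Let $K$ be the least power of two that is at least $\log^3N$. Let $M$ be the largest power of two for which $|P_k|\le N/\log N$. It exists because $M=1$ gives $\log|P_k|=O(ks^2\log\log N)=o(\log N)$.

By the choice of $M$,
$$g-O(s^2\log\log N)\le s(s+2)\log M\le g .\tag{1}$$
Since $s^4\log\log N\le g$, it follows that
$$\log(1/\kappa)=(s-1)(s\log M-\log\ell)\ge(1-O(1/s))\,g .\tag{2}$$
Also $2s^2k/K\le2/\log^2N$, so full leaves cover a $1-o(1)$ fraction of $P_k$.

Take $W=100|P_k|(sk+1)(sM^2+1)$, and read $F(u)$ as an integer in base $W$ with the first digit most significant. By Lemma 8 and a union bound, with probability at least $0.99$ every digit of every value lies in $\{1,\dots,W-sM^2-1\}$.

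On this event the differences in Lemma 7 do not wrap around. Hence a draw from $\mathcal D_{\rm yes}$ is monotone, and in a draw from $\mathcal D_{\rm no}$ every full leaf is violating.

The final poset consists of $\lfloor N/|P_k|\rfloor$ disjoint copies of $P_k$, each carrying the same $F$. It is completed by fewer than $N/\log N$ isolated elements of value zero. A query to it costs at most one query to $F$. By Lemma 4, on the event above a draw from $\mathcal D_{\rm no}$ is $(1/2-o(1))$-far from monotone.

A $k$-round $\varepsilon$-tester therefore distinguishes the two distributions with advantage at least $0.3$, and so does some fixing of its randomness. Lemma 9 gives $q^2\ge0.3/(k\kappa)$. By (2) and $\log k=o(g)$, we get $q\ge2^{(1-o(1))g/2}=N^{(1-o(1))/(2k)}$. ∎

### 3.3 Pruning

For $r\in[k]$, let $\mathsf{Bad}_r$ be the event that some node of depth $r$ contains two distinct elements queried in the first $r$ rounds. Let $\mathsf{Bad}_0$ be the empty event. Lemma 9 follows at once from the next two lemmas.

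**Lemma 10 (Pruning Lemma).** *Under $\mathcal D_{\rm yes}$ we have $\Pr[\mathsf{Bad}_k]\le kq^2\kappa$.*

**Lemma 11 (Good executions).** *The acceptance probabilities of $B$ under $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ differ by at most $\Pr_{\mathcal D_{\rm yes}}[\mathsf{Bad}_k]$.*

*Proof of Lemma 11.* Condition on all keys and offsets, which have the same law in the two distributions. This fixes the leaves and all address digits. Under either distribution, the last digits of elements from distinct leaves are independent and uniform. So a transcript that queries no leaf at both of its elements has the same probability under both. The remaining transcripts then also have the same total probability under both, and the bound follows. ∎

### 3.4 Proof of the pruning lemma

It suffices to show that $\Pr[\mathsf{Bad}_r\setminus\mathsf{Bad}_{r-1}]\le q^2\kappa$ for each $r\in[k]$.

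Condition on the keys and offsets of all nodes of depth at most $r-2$. This determines the nodes of depth $r-1$, and the draws that these nodes own are independent.

Next condition on the answers in the first $r-1$ rounds. Since $B$ is deterministic, this determines its first $r$ batches, and it determines whether $\mathsf{Bad}_{r-1}$ occurs. The new condition says exactly that $F$ takes specified values at a fixed set of points. It is therefore a separate condition on the draw of each node of depth $r-1$.

Suppose that $\mathsf{Bad}_{r-1}$ does not occur. Then each of these draws is conditioned on at most one value. By Lemma 8, the key of every node of depth $r-1$ is still uniform.

Consider two distinct elements from the first $r$ batches. If they lie in different nodes of depth $r-1$, then they lie in different nodes of depth $r$. Otherwise, Lemma 6 shows that they enter the same child with probability at most $\kappa$. A union bound over fewer than $q^2$ pairs finishes the proof. ∎

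## 4 Boolean Lower Bound

*Proof of Theorem 2.* Use the same poset and parameters, but take $W=sM^2+1$. Given $F$, define a Boolean function $f$ on $P_k$ as follows:

- A left element $u$ has $f(u)=1$ if and only if $F(u)=(0,\dots,0,0)$.
- A right element $v$ has $f(v)=0$ if and only if $F(v)=(0,\dots,0,-1)$.

A query to $f$ can be answered with one query to $F$.

The two elements of a violating pair have equal address digits, so they form a full leaf by Lemma 7. Under $\mathcal D_{\rm yes}$ the last digits of a full leaf agree. Hence $f$ is always monotone in that case.

Under $\mathcal D_{\rm no}$, given the keys, each full leaf is violating with probability $W^{-(sk+1)}$. Put $\varepsilon=W^{-(sk+1)}/16$. By (1), $\log(1/\varepsilon)=O((\log N)/s)$, so $\varepsilon=N^{-o(1)}$. On the padded poset, the expected relative distance of $f$ from monotonicity is at least $4\varepsilon$. The distance is therefore at least $2\varepsilon$ with probability at least $2\varepsilon$.

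Given a $k$-round $\varepsilon$-tester with $q$ queries, run $O(\log(1/\varepsilon))$ copies in parallel and take a majority vote, so that the error is at most $\varepsilon/4$. The result distinguishes the two distributions with advantage at least $\varepsilon$. Lemma 9 gives
$$k\kappa\cdot O(q\log(1/\varepsilon))^2\ge\varepsilon .$$
For fixed $k$, (2) now yields $q\ge N^{1/(2k)-o(1)}$. ∎

## 5 Near-Tightness of the Lower Bounds

Fix a linear extension of $P$, and use it to break ties between values of $f$. This does not change which pairs are violating. We may thus assume that $f$ is injective. Our procedures only compare values, so we may further assume that $f$ is a bijection onto $[N]$.

Call a nonempty set $X\subseteq P$ *$\delta$-dense* if it contains at least $\delta|X|$ disjoint violating pairs. Let $\Lambda=\log N+6$.

### 5.1 The tester

**Lemma 12 (One round).** *Let $X\subseteq P$, $h\ge1$, $t\ge1$ and $0<\delta\le1/(256\Lambda)$. There is a randomized procedure that makes one batch of at most $hN^{2/t}\delta^{-17}$ queries and outputs a pair $e$ and a set $T\subseteq X$ with $|T|\le|X|/h$. For every $f$ for which $X$ is $\delta$-dense, with probability at least $\delta^{5t}$, either $e$ is violating or $T$ is $\delta^{5t}$-dense.*

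*Proof of Theorem 3 assuming Lemma 12.* Set
$$h=N^{1/(k+1)},\qquad X_0=P,\qquad \delta_0=\min\{\varepsilon/2,\,1/(256\Lambda)\},\qquad \delta_i=\delta_{i-1}^{5t}.$$
In round $i<k$, apply Lemma 12 to $X_{i-1}$ and $\delta_{i-1}$. This gives a pair $e_i$ and a set $X_i$. Write $\delta=\delta_{k-1}$ and $n=|X_{k-1}|$, so that $n\le h^2$.

In round $k$, query all the pairs $e_i$. Also sample each element of $X_{k-1}$ independently with probability $\min\{1,2/\sqrt{\delta n}\}$, and query the sample unless it has more than $8\sqrt{n/\delta}$ elements. Reject exactly when a violating pair has been seen.

Suppose that $f$ is $\varepsilon$-far from monotone. Then $X_0$ is $\delta_0$-dense by Lemma 4. With probability at least $\prod_{i=1}^{k-1}\delta_i\ge\delta^2$, either some $e_i$ is violating or $X_{k-1}$ is $\delta$-dense.

In the latter case, the sample contains a violating pair with probability at least $1-e^{-4}$. It is too large with probability at most $1/4$. One run therefore rejects with probability at least $\delta^2/2$.

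Run $\lceil4\delta^{-2}\rceil$ independent copies in parallel. They reject with probability at least $2/3$, and together they make $k\,hN^{2/t}\delta^{-O(1)}$ queries. Since $\delta=\delta_0^{(5t)^{k-1}}$ and $k\le1/\delta$, this is the stated bound. ∎

### 5.2 Proof of Lemma 12

We need the following form of the threshold-rank argument of [ABS10, Ste10], which we prove in Section 5.3. Here $w(T\times T)$ denotes the sum of the entries of $w$ on $T\times T$.

**Lemma 13.** *Let $w$ be a nonnegative $n\times n$ matrix, $n\ge2$, whose row and column sums are at most $1$. Let $0<\lambda\le1/4$ and $h,t\ge1$. Suppose that $w(T\times T)<\lambda^t|T|/8$ for every nonempty $T$ with $|T|\le n/h$. Then at most $50hn^{2/t}\lambda^{-2}$ singular values of $w$ exceed $\lambda$.*

Set $n=|X|$, $\lambda=\delta^4$ and $q=\lceil51hN^{2/t}\lambda^{-4}\rceil$. Then $2q\le hN^{2/t}\delta^{-17}$. If $n\le q$, the procedure queries all of $X$ and outputs a violating pair if there is one. So assume that $n>q$.

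There are finitely many functions $f$, and finitely many deterministic comparison-based procedures. By the minimax theorem, it suffices to achieve success probability $\delta^{5t}$ against each prior on the functions for which $X$ is $\delta$-dense. Fix such a prior. For each $f$, fix a family $\mathcal M(f)$ of at least $\delta n$ disjoint violating pairs in $X$.

**The queries.** Draw $q$ *pivots* independently and uniformly from $X$. For $u\in X$, let $Z_u\in\{0,\dots,q\}$ be the number of pivots whose value is smaller than $f(u)$. Note that $f(u)>f(v)$ implies $Z_u\ge Z_v$, and $Z_u>Z_v$ implies $f(u)>f(v)$.

Next draw a uniform $r\in\{0,\dots,q-1\}$, and independent uniform *probes* $y_1,\dots,y_r\in X$. Query the pivots and probes in one batch. The *view* $\Pi$ consists of their locations, the number $r$, and $Z_{y_1},\dots,Z_{y_r}$.

Given $\Pi$, let $Z'$ be an independent copy of the vector $Z$. Define matrices indexed by $X\times X$:
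$$w(u,v)=\Pr[(u,v)\in\mathcal M(f)\mid\Pi],$$
$$G(u,v)=\Pr[Z_u>Z_v\mid\Pi],\qquad J(u,v)=\Pr[Z_u\ge Z'_v\mid\Pi].$$
Let $C=J-G$. The row and column sums of $w$ are at most $1$, and its entries sum to at most $n/2$.

**Claim 14.** *For every view, $\langle w,J\rangle\ge\delta^3n/32$.*

*Proof.* Condition on $\Pi$. Given $f$, call $u$ *high* if an independent copy of $Z_u$ is at least $Z_u$ with probability at most $\delta/4$. Define *low* symmetrically. A fixed element is high with probability at most $\delta/4$, and the same holds for low.

So in expectation, at least $\delta n/2$ pairs $(u,v)\in\mathcal M(f)$ have $u$ not high and $v$ not low. Such a pair satisfies $Z_u\ge Z_v$, and hence $J(u,v)\ge(\delta/4)^2$. Finally, $\langle w,J\rangle$ is the expectation of $\sum_{(u,v)\in\mathcal M(f)}J(u,v)$. ∎

**Claim 15.** *For every view, $\|C\|_*\le2\Lambda n$. With probability at least $1/2$ over the view, $\|C\|_F^2\le2\Lambda n^2/q$.*

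*Proof.* For vectors $a,b\in\{0,\dots,q\}^X$, split the matrix $\mathbf 1[a_u>b_v]$ according to the most significant bit in which $a_u$ and $b_v$ differ. There are at most $\log N+1$ parts. Each part is a sum of all-one rectangles with disjoint rows and disjoint columns, so its nuclear norm is at most $n$. The matrix $\mathbf 1[a_u=b_v]$ has the same form. Averaging gives $\|C\|_*\le(2\log N+3)n\le2\Lambda n$.

For the second bound, let $\mathcal I(u,v)$ be the mutual information, in nats, between $Z_u$ and $Z_v$ given the realized view. Pinsker's inequality gives
$$C(u,v)^2\le2\Pr[Z_u=Z_v\mid\Pi]+\mathcal I(u,v).\tag{3}$$

If the ranks of $u$ and $v$ within $X$ differ by $d$, then $Z_u=Z_v$ with probability $(1-d/n)^q$ over the pivots. Hence
$$\sum_{u,v}\Pr[Z_u=Z_v]\le n(1+2n/q)\le3n^2/q .$$

Now fix $u$, and extend the probes to $y_1,\dots,y_q$. By the chain rule, the information about $Z_u$ revealed by the successive values $Z_{y_1},\dots,Z_{y_q}$ sums to at most $\ln(q+1)$. The $(i+1)$st term of this sum is the expectation of $\mathcal I(u,v)$ for a uniform $v$, given $r=i$. Averaging over $r$ and summing over $u$ gives
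$$\mathbb E\sum_{u,v}\mathcal I(u,v)\le n^2\ln(q+1)/q .$$

By (3), $\mathbb E\|C\|_F^2\le\Lambda n^2/q$. Markov's inequality completes the proof. ∎

**The output.** The procedure outputs a pair $e=(u,v)$ in $X$ with $u\prec v$ that maximizes $G(u,v)$. It also outputs a nonempty set $T$ with $|T|\le n/h$ and $w(T\times T)\ge\lambda^t|T|/8$. If there is no such set, it outputs $T=\emptyset$.

Fix a view that satisfies both bounds in Claim 15. If $G(e)\ge\delta^3/32$, then $e$ is violating with at least this conditional probability.

Otherwise $\langle w,G\rangle\le\delta^3n/64$, and Claim 14 gives $\langle w,C\rangle\ge\delta^3n/64$. Let $R$ be the number of singular values of $w$ above $\lambda$. Splitting $w$ at this threshold and using $\|w\|\le1$, we get
$$\frac{\delta^3n}{64}\le\sqrt R\,\|C\|_F+\lambda\|C\|_*\le n\sqrt{\frac{2\Lambda R}{q}}+\frac{\delta^3n}{128}.$$
It follows that
$$R\ge\frac{q\delta^6}{2^{15}\Lambda}\ge q\lambda^2>50hn^{2/t}\lambda^{-2}.$$

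By Lemma 13, the required set $T$ exists. The number of pairs of $\mathcal M(f)$ inside $T$ is at most $|T|/2$, and its conditional mean is at least $\lambda^t|T|/8$. It is therefore at least $\lambda^t|T|/16$ with conditional probability at least $\lambda^t/8$.

Since $\delta^3/32\ge\lambda^t/8$, the procedure succeeds with overall probability at least $\lambda^t/16$. Both this probability and the density $\lambda^t/16$ are at least $\delta^{5t}$. ∎

### 5.3 Proof of Lemma 13

Let $A=\begin{pmatrix}0&w\\w^{\top}&0\end{pmatrix}$, so that $\|A\|\le1$. Put $\sigma=n/(2h)$ and $\eta=\lambda^t/4$.

Consider a nonempty set $S$ of at most $2\sigma$ indices of $A$, and let $T$ be the set of indices of $w$ that have a copy in $S$. The entries of the principal submatrix $A_S$ sum to at most $2w(T\times T)<\eta|S|$. So some row of $A_S$ has sum less than $\eta$.

Removing such an index repeatedly gives a decomposition $A_S=B+B^\top$, where $B$ is nonnegative with row sums at most $\eta$ and column sums at most $1$. As in [Hay06], this implies
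$$\|A_S\|\le2\sqrt\eta=\lambda^{t/2}\le1/2 .$$

Fix a standard basis vector $p_0$ and let $p_i=A^ip_0$. Each $p_i$ is nonnegative, and its entries sum to at most $1$. Let $S_i$ be the set of entries of $p_i$ that exceed $1/\sigma$. Then $|S_i|\le\sigma$, and the part of $p_i$ outside $S_i$ has Euclidean norm at most $\sigma^{-1/2}$.

Split both $p_i$ and $p_{i+1}$ in this way, and apply the bound above to $S=S_i\cup S_{i+1}$. This gives
$$\|p_{i+1}\|\le\lambda^{t/2}\|p_i\|+2\sigma^{-1/2}.$$

Take $j=\lceil\log n/(t\log(1/\lambda))\rceil$. Then $\lambda^{tj/2}\le n^{-1/2}\le\sigma^{-1/2}$, and so $\|p_j\|\le5\sigma^{-1/2}$. Summing $\|p_j\|^2$ over the $2n$ choices of $p_0$ gives $\operatorname{tr}A^{2j}\le100h$.

Each singular value of $w$ above $\lambda$ contributes more than $2\lambda^{2j}$ to this trace. There are therefore at most $50h\lambda^{-2j}\le50hn^{2/t}\lambda^{-2}$ of them. ∎

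## 6 Discussion and Open Problems

Our bounds determine the order of the exponent for every fixed $k$, but they do not determine its exact value when $k\ge2$. The tester shrinks the domain by a factor of about $q$ per round. The lower bound spends a factor of $q^2$ per level in order to rule out every collision. A construction with fewer cells would have to control what two or three queries in one cell can reveal.

**Problem 1.** Determine the two-round exponent, which lies between $1/4$ and $1/3$.

Theorem 2 needs a vanishing distance, because only the points with one particular address take part in violations.

**Problem 2.** Is the $k$-round complexity polynomial for Boolean functions at a constant distance?

Finally, Theorem 3 bounds queries only. Its tester comes from the minimax theorem, and we make no claim about its running time.
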